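\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\RM}{\mathrm{RM}}
\newcommand{\Ber}{\mathrm{Ber}}
\DeclareMathOperator{\mmse}{\mathsf{mmse}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\supp}{supp}

\title{Reed--Muller Codes Have Scaling Exponent 2\\ on All BMS Channels, Including the BSC}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper studies how close to capacity a Reed--Muller (RM) code of length $N$ and constant rate can operate on a binary memoryless symmetric (BMS) channel. For every $\eta>0$, we prove that a gap of $N^{-1/2+\eta}$ suffices for the block-error probability to vanish, uniformly over all BMS channels. The exponent $1/2$ is optimal. It was previously known for the erasure channel, whereas the best published gap for the binary symmetric channel (BSC) was of order $\log\log N/\sqrt{\log N}$. The proof shows that two random words, one in the code and one in its dual, look independent and identically distributed on affine subspaces of polynomial size. It then shows that, below capacity, this forces decoding to succeed.
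\end{abstract}

\noindent\textbf{Index terms:} binary symmetric channel, finite-length scaling, MAP decoding, MMSE, Reed--Muller codes.

\section{Introduction}

Reed--Muller (RM) codes date from 1954, but only in the last decade have they been shown to achieve capacity. Kudekar et al.~\cite{KKM} settled the binary erasure channel (BEC). Reeves and Pfister~\cite{RP} then treated every binary memoryless symmetric (BMS) channel. For a code of length $N=2^m$ and rate $R$ on a channel of capacity $C>R$, they proved that the bit-error rate of maximum-a-posteriori (MAP) decoding satisfies
\begin{equation}\label{eq:RP}
\mathsf{BER}\le \frac{3\ln m+17}{5\sqrt m\,(C-R)} .
\end{equation}
This bound is useful once the gap $C-R$ is much larger than $\ln m/\sqrt m$. A random code needs a gap only slightly larger than $N^{-1/2}$. Our main result is that RM codes match this exponent.

\begin{thm}\label{thm:main}
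Fix $\alpha\in(0,\frac12)$ and $\eta\in(0,\frac14)$, and let $m\ge m_0(\alpha,\eta)$. Consider any RM code of length $N=2^m$ and rate $R\in[\alpha,1-\alpha]$, and any BMS channel whose capacity satisfies
\[
\Delta:=C-R\ge N^{-1/2+\eta}.
\]
Then the block-error probability under MAP decoding, and hence also the bit-error rate, is at most
\[
\exp\big(-N^{-\eta}\min\{N\Delta^2,\sqrt N\}\big)\le \exp(-N^{\eta}).
\]
\end{thm}

On a binary symmetric channel (BSC) with crossover probability bounded away from $0$ and $\frac12$, the theorem is sharp up to the factors $N^{\pm\eta}$. No code has vanishing block error at a gap of order $N^{-1/2}$~\cite{PPV}. The sphere-packing bound gives an error probability of at least $\exp(-O(N\Delta^2))$. A single minimum-weight RM codeword causes errors with probability at least $\exp(-N^{1/2+o(1)})$. In the usual terminology, RM codes have scaling exponent $2$. Because the available RM rates are about $1/\sqrt m$ apart, the gap is best understood by fixing the code and varying the channel.

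Several papers have strengthened~\eqref{eq:RP}. Abbe and Sandon~\cite{AS} proved that the block-error probability is $2^{-2^{\Omega(\sqrt m)}}$ at any fixed gap, and Pfister and Reeves~\cite{PR} developed the approach through symmetry and nesting further. Recently, Pfister~\cite{Pf} gave a short non-asymptotic bound that vanishes when the gap exceeds a constant multiple of $\ln m/\sqrt m$. To our knowledge, this is the smallest published gap for the BSC.

The two closest results concern scaling directly. Hassani et al.~\cite{HKOPU} showed that, on the BEC and the BSC, the block-error probability rises from $0$ to $1$ in a window of width $N^{-1/2+o(1)}$. Their argument does not locate the window. For the BEC, it was located in~\cite{BEC}, which obtains the gap $N^{-1/2+o(1)}$. Our proof uses neither result. Since the BSC is the worst BMS channel of a given capacity (Lemma~\ref{lem:bsc}), the whole difficulty of Theorem~\ref{thm:main} lies in that channel.

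\subsection{Primary Contributions and Overview}

The proof does not use an area theorem. It studies a single BSC, slightly better than the threshold, near which the minimum mean-squared error (MMSE) is almost constant. Two random words describe this channel. The first, $D$, is the difference between the transmitted codeword and a sample from the posterior. The second, $G$, is a dual codeword drawn from the Fourier spectrum of the square root of the output density. Roughly speaking, $D$ is light when the decoder knows almost everything, and $G$ is light when the code helps it very little. The main steps are as follows.
\begin{itemize}
\item Lemma~\ref{lem:local} shows that $D$ and $G$ are nearly i.i.d.\ on affine subspaces of dimension $\kappa m$. It combines a Nikodym-type set of size about $\sqrt N$ (Lemma~\ref{lem:nik1}) with a martingale argument (Lemma~\ref{lem:stable}). The exponent $1/2$ enters through both.
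\item Lemma~\ref{lem:count} shows that light, locally i.i.d.\ words of an RM code are too rare to matter in a union bound. Applied to $D$, it shows that decoding succeeds. Applied to $G$, it shows that $G$ cannot be light below capacity.
\item Lemma~\ref{lem:product} bounds the entropy of an \emph{arbitrary} random RM codeword by an equivocation for independent noise. It rests on a second Nikodym-type set (Lemma~\ref{lem:nik2}).
\item Lemmas~\ref{lem:localize} and~\ref{lem:spread} use this bound to exclude the case where neither word is light.
\end{itemize}

Several ideas are borrowed. Conditioning on a few coordinates to remove correlations is the pinning method of~\cite{Mon,RT}. Lemma~\ref{lem:light} is a version of the derivative method of~\cite{KLP,SS}. Lemma~\ref{lem:high} combines~\cite{HSS} with~\cite{Pf}. Lemma~\ref{lem:stable} is modeled on Knight's theorem for orthogonal martingales~\cite{Kn}. The word $G$ is the error of the square-root measurement on the dual pure-state channel~\cite{Ren}, although no quantum notions are needed below.

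\subsection{Other Consequences}
\begin{itemize}
\item The transition window of~\cite{HKOPU} on the BSC lies within $N^{-1/2+o(1)}$ of the Shannon limit.
\item The parity-check matrix of an RM code of constant rate compresses a Bernoulli source with vanishing error whenever its number of rows exceeds the source entropy by $N^{1/2+\eta}$.
\end{itemize}

\subsection{Open Problems}

\paragraph{Dispersion.} One expects RM codes to satisfy the normal approximation on the BSC, with a gap of order exactly $N^{-1/2}$ and the optimal constant. We do not prove this. The factor $N^\eta$ is what makes the subspaces in Lemma~\ref{lem:local} large enough to use. We also give no explicit value for $m_0$.

\paragraph{Other codes.} The proof uses the full affine group and the decomposition of RM codes by degree. It would be interesting to find a substitute for BCH codes.

\subsection{Notation}

Logarithms are to base $2$ unless written $\ln$, and $h$ is the binary entropy function. A word is a function $\gamma\colon\F^m\to\F$. Its weight is $|\gamma|$, its restriction to a set $V$ is $\gamma_V$, and its coset modulo a linear code $\cD$ is $[\gamma]_\cD$. Distances between laws are in total variation.

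Throughout, $\cC=\RM(r,m)$ has rate $R\in[\alpha,1-\alpha]$, and $p^*\in(0,\frac12)$ solves $h(p^*)=1-R$. Asymptotic notation refers to $m\to\infty$ and is uniform in $r$. Constants may depend on $\alpha$, $\eta$, and any parameter declared to be fixed. We always take $m$ sufficiently large.

\section{Reed--Muller Codes}

\subsection{Background}

The code $\RM(r,m)$ consists of the polynomial functions on $\F^m$ of degree at most $r$. It is $\{0\}$ for $r<0$ and contains all words for $r\ge m$. Its rate is $R(r,m)=\Pp[\mathrm{Bin}(m,\frac12)\le r]$, its minimum distance is $2^{m-r}$, and its dual is $\RM(m-r-1,m)$. It is invariant under the affine group, which is $3$-transitive~\cite{MS}. Both $\cC$ and $\cC^\perp$ have order $m/2+O(\sqrt m)$.

Translates of an information set are information sets, and they cover all points equally often. Thus, for a code of rate $R'$ and any set $T$, some information set meets $T$ in at least $R'|T|$ points, and some information set meets it in at most $R'|T|$ points.

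Given a linear subspace of dimension $k$, we call its cosets \emph{blocks} and identify each block affinely with $\F^k$. The next two lemmas are consequences of the Plotkin decomposition.

\begin{lem}[Layers]\label{lem:layers}
Let $\Gamma$ be a random word of $\RM(r',m)$, and let $d=r'-\mathrm{Bin}(m-k,\frac12)$. Then $\E_d R(d,k)=R(r',m)$ and
\[
H(\Gamma)\le \E_d\sum_{\text{blocks }V} H\big(\Gamma_V\,\big|\,[\Gamma_V]_{\RM(d,k)}\big).
\]
\end{lem}
\begin{proof}
The first claim holds because binomial variables add. Choose coordinates $(s,v)$ in which the blocks are the sets where $s$ is constant. The coefficient of the monomial $\prod_{i:t_i=1}s_i$ in $\Gamma$ is $\sum_{s\le t}\Gamma(s,\cdot)$, and it has degree at most $r'-|t|$ in $v$. Hence the coset of $\Gamma(t,\cdot)$ modulo $\RM(r'-|t|,k)$ is determined by the blocks with $s\le t$, $s\ne t$. Apply the chain rule in order of increasing $|t|$, and average over all translations of $s$.
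\end{proof}

\begin{lem}[Approximate product]\label{lem:near}
Consider blocks of codimension $j\le m/2$. Let $\cP$ be the code of all words whose restriction to each block lies in $\RM(r-\lfloor j/2\rfloor,m-j)$. Then
\[
\dim(\cC+\cP)-\dim(\cC\cap\cP)=O\big(N\sqrt{(j+1)/m}\big).
\]
\end{lem}
\begin{proof}
Both codes are spanned by monomials in the coordinates $(s,v)$. A monomial of degree $a$ in $s$ belongs to exactly one of them only if its degree in $v$ lies between $r-a$ and $r-\lfloor j/2\rfloor$. For a uniformly random monomial, $\E|a-j/2|\le\sqrt j$, and each degree in $v$ has probability $O(1/\sqrt m)$.
\end{proof}

\subsection{New Observations}

We need two small sets that contain a prescribed configuration next to almost every point. They are analogues of Nikodym sets.

\begin{lem}\label{lem:nik1}
For fixed $\beta\in(0,\frac12)$, there are a constant $\kappa>0$ and a set $A\subset\F^m$ with $|A|\le N^{1/2+\beta}$ such that the following holds. Every $x\notin A$ lies in an affine subspace of dimension $\lfloor\kappa m\rfloor$ whose other points all belong to $A$.
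\end{lem}
\begin{proof}
Put $\ell=\lceil3/\beta\rceil$, and group the coordinates into $n=\lfloor m/\ell\rfloor$ symbols of $\ell$ bits, ignoring any leftover bits. Let $A$ consist of the points with at least $(\frac12-\frac\beta3)n$ zero symbols. Then $|A|\le 2^n2^{m-(1/2-\beta/3)n\ell}\le N^{1/2+\beta}$.

For small $\kappa$, the Gilbert--Varshamov bound gives a binary linear code of length $n$, dimension $\lfloor\kappa m\rfloor$, and distance at least $(\frac12-\frac\beta3)n$. For a codeword $u$, let $x^u$ be $x$ with the symbols in $\supp u$ set to zero. The map $u\mapsto x^u$ is affine, and $x^u\in A$ for $u\neq0$. In particular $x^u\ne x$ for $u\ne0$, so the map is injective.
\end{proof}

The second set is larger, but it handles subspaces of nearly full dimension.

\begin{lem}\label{lem:nik2}
Fix an integer $J\ge6$. There are $k\in[(1-3/J)m,m]$ and a set $A\subset\F^m$ with $|A|\le 2^{-\Omega(m)}N$ such that all but an $o(1)$ fraction of the points of $\F^m$ and of $\F^k$ can be labeled \emph{good} in the following way. For all good $y\in\F^m$ and $v\in\F^k$, some injective affine map $\F^k\to\F^m$ sends $v$ to $y$ and sends every lexicographic predecessor of $v$ into $A$.
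\end{lem}
\noindent The proof is in Section~\ref{sec:proofs}.

\section{Background}

\subsection{Binary Memoryless Symmetric Channels}

A BMS channel is a BSC whose crossover probability $P$ is random and known to the receiver. Its capacity is $1-\E h(P)$. The following comparison is standard~\cite{Sas}.

\begin{lem}\label{lem:bsc}
For any random input word $X$, the BSC maximizes $H(X|Y)$ among all BMS channels of a given capacity.
\end{lem}
\begin{proof}
Let $h(p)=\E h(P)$, and write $u*p=u(1-p)+p(1-u)$. For an input bit with prior $u$, Mrs.\ Gerber's lemma gives $\E h(u*P)-\E h(P)\ge h(u*p)-h(p)$. Replace the channel by a BSC one coordinate at a time, conditioning on all the other outputs.
\end{proof}

From now on, unless stated otherwise, $X$ is uniform on $\cC$ and $Y=X+Z$, where $Z$ is i.i.d.\ $\Ber(p)$ and independent of $X$. We write $\rho=1-2p$ and $\sigma_x=(-1)^{X_x}$. The parameter $p$ always lies within $o(1)$ of $p^*$, so it is bounded away from $0$ and $\frac12$.

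\subsection{MMSE}

For an observation $O$, let $\mmse(X_x|O)=\E(\sigma_x-\E[\sigma_x|O])^2$. If $O'$ determines $O$, then
\[
\mmse(X_x|O)-\mmse(X_x|O')=\E\big(\E[\sigma_x|O']-\E[\sigma_x|O]\big)^2 .
\]
Define $M_x=\E[\sigma_x|Y]$ and the extrinsic mean $\mu_x=\E[\sigma_x|Y_{\sim x}]$, which omits $Y_x$. Bayes' rule gives
\begin{equation}\label{eq:bayes}
M_x=\frac{\mu_x+\rho(-1)^{Y_x}}{1+\rho(-1)^{Y_x}\mu_x}.
\end{equation}
For each value of $Y_x$, this map and its inverse have bounded Lipschitz constants. By linearity of the code, $\sigma_xM_x$ and $\sigma_x\mu_x$ depend only on $Z$~\cite{RP}. The function $\cM(p)=\mmse(X_x|Y)$ is non-decreasing in $p$ and does not depend on $x$.

\subsection{Entropy and Transport}

Marton's inequality~\cite{Mar} states that a law $P$ and a product law $Q$ on $n$ coordinates can be coupled with expected Hamming distance at most $\sqrt{n\,\mathrm{KL}(P\|Q)/2}$, where the divergence is in nats.

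Suppose that two random words $U,U'$ of length $n$ satisfy $\E|U+U'|\le\epsilon n$, with $\epsilon\le\frac12$. Then $H(U+U')\le nh(\epsilon)$. Conditioning on $U+U'$ shows that, for every linear code $\cD$,
\begin{equation}\label{eq:cont}
\big|H([U]_\cD)-H([U']_\cD)\big|\le nh(\epsilon),\qquad
\big|H(U|[U]_\cD)-H(U'|[U']_\cD)\big|\le nh(\epsilon).
\end{equation}

Note that $H(X|Y)=H(Z|[Z]_\cC)$. At $p=p^*-m^{-1/4}$, this quantity is $o(N)$ by~\eqref{eq:RP}. By~\eqref{eq:cont}, the same is true at $p^*$. By degradation, it follows that
\begin{equation}\label{eq:cap}
H([U]_\cC)=H(U)-o(N)
\end{equation}
uniformly over all words $U$ with independent bits satisfying $\Pp[U_x=1]\le p^*$.

\subsection{Weight Enumerators}

Set $L=2^{-m^{0.6}}N$. We use two bounds, which are proved in Section~\ref{sec:proofs}.

\begin{lem}[Very light words]\label{lem:light}
For $\cD\in\{\cC,\cC^\perp\}$ and fixed $b\in(0,1)$,
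\[
\sum_{\gamma\in\cD,\ 0<|\gamma|\le L}b^{|\gamma|}\le\exp(-N^{1/2-o(1)}).
\]
\end{lem}

\begin{lem}[High-rate codes]\label{lem:high}
Fix $\kappa>0$, and let $k=\lfloor\kappa m\rfloor$ and $t(d)=(d-k/2)/\sqrt k$. There is an absolute constant $C_0$ such that, whenever $1\le t(d)\le\ln m$, the number $\theta_d=\exp(-C_0t(d)^2)$ satisfies
\[
\sum_{\gamma\in\RM(d,k),\ \gamma\neq0}\theta_d^{|\gamma|}\le\frac1N .
\]
The sum of $\theta_d^{|\gamma|}$ over any coset of $\RM(d,k)$ is at most $2$.
\end{lem}

\section{Preliminary Results}

\subsection{Side Information Versus Lower Noise}

The first lemma says that a small reduction of the noise is worth more than any short message.

\begin{lem}\label{lem:bits}
Let $X$ be any random word on a finite set $T$. Let $Y$ and $Y^+$ be its outputs on BSCs with crossover probabilities $p$ and $p-\delta$, where $0<\delta=o(1)$. For every discrete $\zeta$ jointly distributed with $(X,Y)$,
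\[
\sum_{x\in T}\mmse(X_x|Y^+)\le\sum_{x\in T}\mmse(X_x|Y,\zeta)+O\big(H(\zeta)/\delta\big).
\]
\end{lem}
\begin{proof}
Write $Y=Y^++e$, where $e$ is i.i.d.\ $\Ber(\delta')$, independent of $(X,Y^+)$, and $\delta'=\Theta(\delta)$. We may generate $e$ from $Z=X+Y$ using randomness independent of $(X,Y,\zeta)$. Then the $e_x$ are conditionally independent, and $\Pp[e_x=1|Z]=\pi_{Z_x}$. Bayes' rule gives
\[
\pi_1=\delta'\,\frac{1-p+\delta}{p},\qquad \pi_0=\delta'\,\frac{p-\delta}{1-p},
\]
so $\pi_0$, $\pi_1$, and $\pi_1-\pi_0$ are all $\Theta(\delta)$.

Order $T$, and let $O_x=(Y,e_{<x})$. The divergence between $\Ber(s)$ and $\Ber(s')$ is at least $(s-s')^2/(2\max\{s,s'\})$. Therefore
\begin{align*}
I(\zeta;e_x|O_x)&\ge\Omega(\delta)\,\E\big(\Pp[Z_x=1|O_x,\zeta]-\Pp[Z_x=1|O_x]\big)^2\\
&=\Omega(\delta)\big(\mmse(X_x|O_x)-\mmse(X_x|O_x,\zeta)\big).
\end{align*}
The left sides sum to $I(\zeta;e|Y)\le H(\zeta)$. To finish, observe that $\mmse(X_x|Y^+)=\mmse(X_x|Y^+,e)\le\mmse(X_x|O_x)$ and $\mmse(X_x|O_x,\zeta)\le\mmse(X_x|Y,\zeta)$.
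\end{proof}

\subsection{Stable Maps Are Locally Independent}

Call $F\colon\F^N\to[0,1]^N$ \emph{$\epsilon$-stable} if $\E\|F(Z)-F(\tilde Z)\|_1\le\epsilon N$ for every coupling of two i.i.d.\ $\Ber(p)$ words with $\E|Z+\tilde Z|\le2\sqrt N$.

\begin{lem}\label{lem:stable}
Suppose that $F$ is $\epsilon$-stable and commutes with the affine permutations of the coordinates. For every affine subspace $V$ of dimension $k$, the mixture $\E\bigotimes_{x\in V}\Ber(F_x(Z))$ is within $O(8^k\epsilon^{1/6})$ of the i.i.d.\ $\Ber(\E F_x(Z))$ law.
\end{lem}
\begin{proof}
We first note that stability implies concentration. Let $Q$ be a function of at most $2N$ i.i.d.\ bits, and split their law into two halves at the median of $Q$, randomizing ties. Each half has divergence at most $\ln2$ from the whole. By Marton's inequality, the two halves can be coupled at expected distance at most $2\sqrt N$. Swapping the two samples with probability $\frac12$ gives a coupling of the original law with itself. Under this coupling,
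\begin{equation}\label{eq:conc}
\E|Q-\tilde Q|=2\,\E|Q-\mathrm{med}\,Q|\ge\E|Q-\E Q|.
\end{equation}

We may assume $\epsilon\le 1$. Let $n=\lfloor\epsilon^{-1/3}\rfloor$, and reveal the bits of $Z$ in a fixed order. The squared increments of the Doob martingale of $F$ have total expectation at most $N/4$. Each has expectation at most $\epsilon N$, by stability under resampling one bit. We can therefore group the bits into at most $n$ consecutive batches so that the following holds. If $F^i$ is the conditional mean of $F$ given the first $i$ batches and $\Xi^i=F^i-F^{i-1}$, then $\E\|\Xi^i\|_2^2\le2N/n$.

Each $F^i$ is $\epsilon$-stable. Indeed, keep a given coupling on the first $i$ batches, use identical fresh bits elsewhere, and apply Jensen's inequality. Fix $i$ and write $\Xi=\Xi^i$. Let $\Xi'$ be a conditionally independent copy of $\Xi$ given the first $i-1$ batches. Both
\[
Q_1=\langle\Xi,\Xi'\rangle/N\qquad\text{and}\qquad Q_2=\|\Xi\|_2^2/N
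\]
change by at most $4\epsilon$ in expectation under the couplings in~\eqref{eq:conc}. They are bounded by $1$, and $\E Q_1=0$. Write $\E_{i-1}$ for the conditional expectation given the first $i-1$ batches. Then
\begin{align}
\frac1{N^2}\sum_{x,x'}\E\big(\E_{i-1}[\Xi_x\Xi_{x'}]\big)^2&=\E Q_1^2\le4\epsilon,\label{eq:pair}\\
\frac1{N^3}\sum_{x,x',x''}\E|\Xi_x\Xi_{x'}\Xi_{x''}|&\le\E Q_2^{3/2}=O(n^{-3/2}+\epsilon).\label{eq:triple}
\end{align}

Let $\nu_i=\E\bigotimes_{x\in V}\Ber(F^i_x)$. Expand $\bigotimes_{x\in V}\Ber(F_x^{i-1}+\theta\Xi_x)$ to second order at $\theta=0$, and evaluate at $\theta=1$. The linear term has mean zero. The measure is a probability measure for all $\theta\in[0,1]$, which bounds the third derivative. We obtain
\[
\|\nu_i-\nu_{i-1}\|_1\le2\sum_{x\ne x'\in V}\E\big|\E_{i-1}[\Xi_x\Xi_{x'}]\big|
+\frac43\sum_{\text{distinct }x,x',x''\in V}\E|\Xi_x\Xi_{x'}\Xi_{x''}|.
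\]
The first and last of the $\nu_i$ are the two laws in the statement. Their distance does not depend on $V$, by symmetry, so we may average over a uniformly random $V$. By $3$-transitivity, the pairs and triples above become uniform among distinct pairs and triples. Now~\eqref{eq:pair} and~\eqref{eq:triple} bound the distance by $O(8^kn(\sqrt\epsilon+n^{-3/2}))=O(8^k\epsilon^{1/6})$.
\end{proof}

\subsection{Light Words That Are Locally Independent}

\begin{lem}\label{lem:count}
Fix $\kappa\in(0,\frac12)$ and $b\in(0,1)$, and let $k=\lfloor\kappa m\rfloor$. There is a constant $\omega_1>0$ with the following property. Let $\Gamma$ be a random word of $\cD\in\{\cC,\cC^\perp\}$. Suppose that, for some $\omega\le\omega_1$, its restriction to every affine subspace of dimension $k$ is within $N^{-\kappa}$ of i.i.d.\ $\Ber(\omega)$. Then there is a set $\cA\subseteq\cD$ containing $0$ such that $\Pp[\Gamma\in\cA]=1-o(1)$ and
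\begin{equation}\label{eq:row}
\max_{g\in\cA}\ \sum_{g'\in\cA,\ g'\ne g}b^{|g+g'|}=o(1).
\end{equation}
\end{lem}
\begin{proof}
Let $r'$ be the order of $\cD$, let $d=r'-\mathrm{Bin}(m-k,\frac12)$, and let $t=t(d)$. Since $r'=m/2+O(\sqrt m)$, Hoeffding's inequality gives $\Pp[t>u]\le\exp(-\kappa u^2/2)$ for all $u$ above a constant. We can thus choose a constant $t_0\ge2$ such that
\begin{equation}\label{eq:t0}
\E\big[\log(1/\theta_d)\,\mathbf 1\{t_0<t\le\ln m\}\big]\le\tfrac14\log(1/b).
\end{equation}
Let $d_0$ be the largest integer with $t(d_0)\le t_0$, and define $\omega_1$ by $2\sqrt{\omega_1}=\exp(-C_0t_0^2)$.

Fix a partition into blocks of dimension $k$. Call a word on a block \emph{regular} if it is the unique lightest word in its coset modulo $\RM(d_0,k)$. By the Bhattacharyya bound and Lemma~\ref{lem:high}, an i.i.d.\ $\Ber(\omega)$ word is irregular with probability at most
\[
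\sum_{\gamma\in\RM(d_0,k),\ \gamma\ne0}(2\sqrt\omega)^{|\gamma|}\le1/N.
\]
Let $\cA$ consist of the words of $\cD$ that are irregular on at most a fraction $N^{-\kappa/2}$ of the blocks. Then $0\in\cA$, and Markov's inequality gives $\Pp[\Gamma\in\cA]=1-o(1)$.

Fix $g\in\cA$. The terms of~\eqref{eq:row} with $|g+g'|\le L$ are covered by Lemma~\ref{lem:light}. For $w>L$, let $\Gamma'$ be uniform among the words of weight $w$ in $g+\cA$, assuming there are any. We bound
\[
S_d=\sum_V H\big(\Gamma'_V\,\big|\,[\Gamma'_V]_{\RM(d,k)}\big)
\]
in three ranges of $d$.
\begin{itemize}
\item If $t\le t_0$, then the coset determines $\Gamma'_V$ whenever $\Gamma'_V+g_V$ is regular. Spending one bit per block to indicate regularity gives $S_d\le N2^{-k}+N^{1-\kappa/2}=o(w)$.
\item If $t_0<t\le\ln m$, compare the conditional law of $\Gamma'_V$ with the law proportional to $\theta_d^{|\gamma|}$ on the coset. Lemma~\ref{lem:high} gives $S_d\le w\log(1/\theta_d)+N2^{-k}$.
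\item If $t>\ln m$, then $S_d\le Nh(w/N)\le(m+2)w$. This range has probability $o(1/m)$.
\end{itemize}
Lemma~\ref{lem:layers} and~\eqref{eq:t0} now give $H(\Gamma')\le\frac w2\log(1/b)$. So $g+\cA$ has at most $b^{-w/2}$ words of weight $w$. Summing over $w>L$ proves~\eqref{eq:row}.
\end{proof}

\subsection{The Entropy of an Arbitrary Random Codeword}

\begin{lem}\label{lem:product}
For every random word $D$ of $\cC$, there is a set $T$ with $|T|=o(N)$ such that the following holds. Put $\xi=D_T$. Given $\xi$, let $\tilde D$ have independent bits with the same conditional marginals as $D$. Then
\[
H(D|\xi)\le H\big(\tilde D\,\big|\,[\tilde D]_\cC,\xi\big)+o(N).
\]
The $o(N)$ terms are uniform in the law of $D$.
\end{lem}
\begin{proof}
It suffices to prove the bound with error $O(J^{-1/2})N+o(N)$ for each fixed $J$, and then let $J$ grow slowly. Take $k$ and $A$ from Lemma~\ref{lem:nik2}.

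\emph{Step 1: decoupling within blocks.} Let $g,g_1,g_2,\ldots$ be independent uniform affine permutations, and let $T_n=g_1A\cup\dots\cup g_nA$. Below, all information quantities are computed for fixed permutations, and $\E$ averages over the permutations. The quantity $\frac1N\sum_x\E H(D_x|D_{T_n})$ is non-increasing in $n$ and lies in $[0,1]$. Hence, for some $n<m$, the random set $T=T_n$ satisfies
\[
\frac1N\sum_y\E\, I(D_{gy};D_{gA}|D_T)\le\frac1m .
\]
Note that $|T|\le m|A|=o(N)$. Fix a good $y$ whose term is at most $2/m$.

Let $\iota\colon\F^k\to\F^m$ be a uniformly random injective affine map. It has the same law as the composition of $g$ with any one of the maps in Lemma~\ref{lem:nik2}. Therefore, for every good $v$,
\[
\E\, I\big(D_{\iota v};(D_{\iota u})_{u<v}\,\big|\,D_T\big)\le2/m .
\]
For the other $v$, this quantity is at most $1$. Sum over $v$, and note that the image of $\iota$ is a random block of a random linear subspace. It follows that we can fix $T$ and a partition into blocks of dimension $k$ such that
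\begin{equation}\label{eq:TC}
\sum_V\Big(\sum_{x\in V}H(D_x|\xi)-H(D_V|\xi)\Big)=o(N).
\end{equation}

\emph{Step 2: passing to the product code.} Let $\cP$ be the code of Lemma~\ref{lem:near} for these blocks, and let $\mathcal I$ be its component code. Since $D\in\cC$, we have $H([D]_\cP)\le\dim(\cC+\cP)-\dim\cP=O(J^{-1/2})N$. Thus
\[
H(D|\xi)\le\sum_VH\big(D_V\,\big|\,[D_V]_{\mathcal I},\xi\big)+O(J^{-1/2})N .
\]
The summand in~\eqref{eq:TC} is the divergence of $D_V$ from $\tilde D_V$ given $\xi$. By Marton's inequality, \eqref{eq:cont}, and concavity, replacing each $D_V$ by $\tilde D_V$ changes the last sum by $o(N)$. The blocks of $\tilde D$ are conditionally independent, so the new sum equals $H(\tilde D|[\tilde D]_\cP,\xi)$. Finally,
\[
H\big(\tilde D\,\big|\,[\tilde D]_\cP,\xi\big)\le H\big(\tilde D\,\big|\,[\tilde D]_{\cC+\cP},\xi\big)
\le H\big(\tilde D\,\big|\,[\tilde D]_\cC,\xi\big)+\dim(\cC+\cP)-\dim\cC,
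\]
and Lemma~\ref{lem:near} applies once more.
\end{proof}

For a set $B$ of coordinates, let $\rk(B)$ be the rank of the corresponding columns of a parity-check matrix of $\cC$. Equivalently, $|B|-\rk(B)$ is the dimension of the subcode supported on $B$. Information sets of $\cC^\perp$ show that $\rk(B)\ge(1-R)|B|$. Put $\omega_*=2p(1-p)$.

The next lemma describes any two noise words that share a syndrome. They agree outside a set for which this rank bound is nearly tight, and inside it they disagree as often as independent words would.

\begin{lem}\label{lem:localize}
Let $p\le p^*$. Let $Z$ and $Z'$ each be i.i.d.\ $\Ber(p)$, coupled so that $D=Z+Z'\in\cC$. Then there is a random set $B\supseteq\supp D$ such that
\[
\E|B|=\E|D|/\omega_*+o(N),\qquad \E\rk(B)\le(1-R)\,\E|B|+o(N).
\]
\end{lem}
\begin{proof}
Take $\xi$ and $\tilde D$ from Lemma~\ref{lem:product}, and put $\omega_x=\Pp[D_x=1|\xi]$. We have $H(\xi)=o(N)$ and
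\[
H(Z_x|D_x,\xi)=H(Z_x|\xi)+H(Z'_x|Z_x,\xi)-H(D_x|\xi).
\]
Since $H(Z|\xi)\ge Nh(p)-o(N)$ and $H(Z_x|\xi)\le h(p)$, it follows that
\[
H(D|\xi)\ge H(Z|\xi)-H(Z|D,\xi)\ge\sum_x\big(H(D_x|\xi)-H(Z'_x|Z_x,\xi)\big)-o(N).
\]
The bound of Lemma~\ref{lem:product} equals $\sum_xH(D_x|\xi)-H([\tilde D]_\cC|\xi)+o(N)$. Hence
\begin{equation}\label{eq:upper}
H\big([\tilde D]_\cC\,\big|\,\xi\big)\le\sum_xH(Z'_x|Z_x,\xi)+o(N).
\end{equation}
We compare this with two lower bounds.

\emph{First lower bound.} Given $\xi$, the bit $\tilde D_x$ is the sum of a $\Ber(\min\{\omega_x,1-\omega_x,p\})$ bit and an independent bit. Adding an independent word does not decrease syndrome entropy, so~\eqref{eq:cap} gives
\begin{equation}\label{eq:lower}
H\big([\tilde D]_\cC\,\big|\,\xi\big)\ge\sum_x\E\min\{h(\omega_x),h(p)\}-o(N).
\end{equation}

Consider a pair of bits $(z,z')$ with both marginals $\Ber(p)$ and disagreement probability $\omega$. Then $H(z'|z)\le\min\{h(\omega),h(p)\}$. Equality requires that either $z+z'$ or $z'$ be independent of $z$. In the first case $p*\omega=p$, so $\omega=0$. In the second case $\omega=\omega_*$.

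Now let $x$ be uniformly random. Since $\sum_xI(Z_x;\xi)$ and $\sum_xI(Z'_x;\xi)$ are both $o(N)$, the marginals of $(Z_x,Z'_x)$ given $\xi$ converge to $\Ber(p)$ in probability. By~\eqref{eq:upper} and~\eqref{eq:lower}, the expected slack in the inequality of the previous paragraph is at most $o(1)$. Continuity and compactness therefore force the distance from $\omega_x$ to $\{0,\omega_*\}$ to converge to $0$ in probability. For $B_0=\{x:\omega_x>\omega_*/2\}$, this gives
\begin{equation}\label{eq:polar}
\sum_x\E\big|\omega_x-\omega_*\mathbf 1\{x\in B_0\}\big|=o(N),\qquad
\sum_xH(Z'_x|Z_x,\xi)\le h(p)\,\E|B_0|+o(N).
\end{equation}

\emph{Second lower bound.} Fix $\xi$. Let $U$ and $U'$ be independent words that are i.i.d.\ $\Ber(p)$ on $B_0$ and zero elsewhere. By~\eqref{eq:polar} and~\eqref{eq:cont}, replacing $\tilde D$ by $U+U'$ changes the expected syndrome entropy by $o(N)$.

For $S\subseteq B_0$, let $\Psi(S)$ be the entropy of the syndrome of $U$ plus an independent uniform word supported on $S$. The function $\Psi$ is submodular, because data processing shows that independent summands have diminishing returns in entropy. The word $U'$ is uniform on a random set $S$ that contains each point of $B_0$ independently with probability $2p$. Adding the points one at a time and using submodularity, we get
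\[
H([U+U']_\cC)\ge\E\Psi(S)\ge(1-2p)\Psi(\emptyset)+2p\,\Psi(B_0).
\]
Here $\Psi(\emptyset)=h(p)|B_0|-o(N)$ by~\eqref{eq:cap}, and $\Psi(B_0)=\rk(B_0)$. Comparing with~\eqref{eq:upper} and~\eqref{eq:polar} yields
\[
\E\rk(B_0)\le h(p)\,\E|B_0|+o(N)\le(1-R)\,\E|B_0|+o(N).
\]
By~\eqref{eq:polar}, $\E|B_0|=\E|D|/\omega_*+o(N)$ and $\E|\supp D\setminus B_0|=o(N)$. Take $B=B_0\cup\supp D$.
\end{proof}

A proper subset that contains a locally independent word cannot have such a small rank.

\begin{lem}\label{lem:spread}
Fix $\kappa,\omega_1\in(0,\frac12)$, and let $k=\lfloor\kappa m\rfloor$. Suppose that, for some $\omega\in[\omega_1,1)$, the restriction of $D$ to every affine subspace of dimension $k$ is within $o(1)$ of i.i.d.\ $\Ber(\omega)$. Then there is a constant $c>0$ such that every random set $B\supseteq\supp D$ satisfies
\[
\E\rk(B)\ge(1-R)\,\E|B|+c\,(N-\E|B|)-o(N).
\]
\end{lem}
\begin{proof}
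Let $\rk_d$ be the rank function for $\RM(d,k)$, and let $\lambda_d=1-R(d,k)$. Apply Lemma~\ref{lem:layers} to a uniform word of the subcode of $\cC$ supported on $B$. Its conditional entropy on a block $V$ is at most $|B\cap V|-\rk_d(B\cap V)$. Hence
\[
\rk(B)\ge\E_d\sum_V\rk_d(B\cap V),\qquad \E_d\lambda_d=1-R .
\]
For every $d$, we have $\rk_d(B\cap V)\ge\lambda_d|B\cap V|$.

Suppose that $\lambda_d\le\omega_1/2$, and send the dual of $\RM(d,k)$ over the BEC of capacity $\omega$. If $S$ is the unerased set, the equivocation is $\lambda_d2^k-\E\rk_d(S)$. This is $o(2^k)$ by~\eqref{eq:RP}. The set $B\cap V$ contains $\supp D\cap V$, whose law is within $o(1)$ of that of $S$. Thus $\sum_V\E\rk_d(B\cap V)\ge\lambda_dN-o(N)$ for these $d$.

The claim follows with $\E_d[\lambda_d\mathbf 1\{\lambda_d\le\omega_1/2\}]$ in place of $c$. The variable $t(d)$ is asymptotically Gaussian with bounded mean and fixed positive variance. By the central limit theorem, this expectation is bounded away from zero.
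\end{proof}

\section{Proof of Main Result}

\subsection{Two Random Words on a Plateau}

Put $\delta=N^{-1/2+\eta/2}$. The interval $[p^*-2N^{-1/2+\eta},\,p^*-N^{-1/2+\eta}]$ contains at least $N^{\eta/2}/3$ disjoint subintervals of length $2\delta$. Since $\cM$ is non-decreasing with values in $[0,1]$, the interval contains a point $p$ such that
\begin{equation}\label{eq:plateau}
\cM(p+\delta)-\cM(p-\delta)\le3N^{-\eta/2}.
\end{equation}
We fix this $p$ until Section~\ref{sec:finish}.

Let $X'$ be a sample from the posterior of $X$ given $Y$, and define
\[
D=X+X'\in\cC .
\]
The pairs $(X',Y)$ and $(X,Y)$ have the same law, so $Z'=Z+D$ is also i.i.d.\ $\Ber(p)$.

Let $f(y)=2^N\Pp[Y=y]$ be the density of the output. We take Fourier coefficients with respect to the uniform measure and the characters $\chi_g(y)=(-1)^{\sum_xg_xy_x}$. Then
\[
\hat f(g)=\rho^{|g|}\,\mathbf 1\{g\in\cC^\perp\}.
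\]
The function $\sqrt f$ has unit norm and is invariant under translation by $\cC$. We can therefore define a random word $G\in\cC^\perp$ by
\[
\Pp[G=g]=\widehat{\sqrt f}(g)^2 .
\]
Finally, set
\[
\psi(\mu)=\tfrac12\big(1-\sqrt{1-\rho^2\mu^2}\big),\qquad
\omega=\Pp[D_x=1]=\tfrac12(1-\E M_x^2),\qquad \omega^\perp=\E\psi(\mu_x).
\]

\begin{lem}[Local law]\label{lem:local}
There is a constant $\kappa\in(0,\frac12)$ such that, for every affine subspace $V$ of dimension $k=\lfloor\kappa m\rfloor$, the laws of $D_V$ and $G_V$ are within $N^{-\kappa}$ of i.i.d.\ $\Ber(\omega)$ and i.i.d.\ $\Ber(\omega^\perp)$, respectively.
\end{lem}
\begin{proof}
Take $A$ and $\kappa$ from Lemma~\ref{lem:nik1} with $\beta=\eta/4$, and decrease $\kappa$ so that $\kappa\le\eta/200$.

\emph{Step 1: the posterior on $V$ is nearly a product.} Let $O=Y_{V^c}$. For $v\in V$, put
\[
\cM_0=\mmse(X_v|O,Y_v),\qquad \cM_1=\mmse(X_v|Y,X_{V\setminus v}).
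\]
By affine invariance, these numbers do not depend on $(V,v)$. For each $x\notin A$, Lemma~\ref{lem:nik1} provides a pair with $v=x$ and $V\setminus x\subseteq A$. Hence
\[
\cM_1\ge\mmse(X_x|Y,X_A),\qquad \cM_0\le\mmse(X_x|Y_{A^c})\qquad(x\notin A).
\]
Lemma~\ref{lem:bits} with $\zeta=X_A$ gives $\cM_1\ge\cM(p-\delta)-O(|A|/\delta N)$. Next, apply Lemma~\ref{lem:bits} on $T=A^c$, with crossover probabilities $p+\delta$ and $p$. Take $\zeta$ to be the output on $A$ at crossover probability $p+\delta$. This gives $\cM_0\le\cM(p+\delta)+O(|A|/\delta N)$. By~\eqref{eq:plateau},
\[
\cM_0-\cM_1=O(N^{-\eta/4}).
\]
Let $\mu^0_v=\E[\sigma_v|O]$ and $\mu^1_v=\E[\sigma_v|O,X_{V\setminus v}]$. The Bayes update~\eqref{eq:bayes} has a Lipschitz inverse, so also $\E(\mu^1_v-\mu^0_v)^2=O(N^{-\eta/4})$.

By orthogonal projection, the same bounds hold for any observation lying between the two extremes. Revealing the bits of $X_V$ one at a time then gives the following statements. Each holds up to an expected total variation error of $O(2^kN^{-\eta/8})$.
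\begin{itemize}
\item[(a)] Given $Y$, the signs $\sigma_v$, $v\in V$, are independent with means $M_v$.
\item[(b)] Given $O$, the signs $\sigma_v$, $v\in V$, are independent with means $\mu_v^0$.
\end{itemize}
We also obtain $\E(\mu_v-\mu_v^0)^2=O(N^{-\eta/4})$.

\emph{Step 2: $D_V$ and $G_V$ are mixtures of products.} Define
\[
F_x(Z)=\tfrac12(1-\sigma_xM_x),\qquad F^\perp_x(Z)=\psi(\mu_x).
\]
By (a), the law of $D_V$ is within $O(2^kN^{-\eta/8})$ of $\E\bigotimes_{v\in V}\Ber(F_v)$.

For $G_V$, apply Parseval's identity in the coordinates outside $V$. It shows that the law of $G_V$ is the average over $O$ of the squared Fourier spectrum of $\sqrt{f_O}$, where $f_O$ is the density of $Y_V$ given $O$. By (b), $f_O$ is close to the product density with sign means $\rho\mu_v^0$. For that product density, the squared spectrum of the square root is $\bigotimes_v\Ber(\psi(\mu_v^0))$.

If two densities are at total variation distance $\tau$, their square roots are within $\sqrt{2\tau}$ in $L^2$. Their squared spectra are then within $\sqrt{2\tau}$ in total variation. Since $\psi$ is Lipschitz, the law of $G_V$ is within $O(2^kN^{-\eta/16})$ of $\E\bigotimes_{v\in V}\Ber(F_v^\perp)$.

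\emph{Step 3: the two maps are stable.} Let $(Z,\tilde Z)$ be a coupling with $\E|Z+\tilde Z|\le2\sqrt N$, independent of $X$. Put $\tilde Y=X+\tilde Z$ and $\zeta=Z+\tilde Z$. Then $H(\zeta)=O(m\sqrt N)$. Lemma~\ref{lem:bits} and~\eqref{eq:plateau} give
\[
\frac1N\sum_x\E\big(\E[\sigma_x|Y]-\E[\sigma_x|Y,\zeta]\big)^2=O(mN^{-\eta/2}),
\]
and the same holds with $\tilde Y$ in place of $Y$. The pairs $(Y,\zeta)$ and $(\tilde Y,\zeta)$ determine each other, so
\[
\frac1N\sum_x\E\big|M_x(Y)-M_x(\tilde Y)\big|=O(\sqrt m\,N^{-\eta/4}).
\]
By~\eqref{eq:bayes}, the same bound holds for $\mu_x$, because $Y$ and $\tilde Y$ differ in at most $2\sqrt N$ places on average. Thus $F$ and $F^\perp$ are $N^{-\eta/5}$-stable. Both commute with affine permutations.

By Lemma~\ref{lem:stable}, the mixtures of Step 2 are within $O(8^kN^{-\eta/30})$ of the stated i.i.d.\ laws. Since $\kappa\le\eta/200$, the total error is at most $N^{-\kappa}$.
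\end{proof}

\subsection{Decoding Succeeds on the Plateau}

\begin{lem}\label{lem:success}
At the point $p$ of~\eqref{eq:plateau}, $\Pp[D\ne0]=o(1)$.
\end{lem}
\begin{proof}
Fix $b<1$ that exceeds both $\rho$ and $2\sqrt{p(1-p)}$. Take $\kappa$ from Lemma~\ref{lem:local}, and then take $\omega_1$ from Lemma~\ref{lem:count}. We show that the first case below gives the result and that the other two are impossible.

\emph{Case 1: $\omega\le\omega_1$.} Apply Lemma~\ref{lem:count} to $D$. For a nonzero codeword $\gamma$,
\[
\Pp[D=\gamma]=\sum_y\frac{\Pp[y|0]\,\Pp[y|\gamma]}{\sum_{\gamma'\in\cC}\Pp[y|\gamma']}
\le\sum_y\sqrt{\Pp[y|0]\,\Pp[y|\gamma]}\le b^{|\gamma|}.
\]
Using~\eqref{eq:row} with $g=0$, we get
\[
\Pp[D\ne0]\le\Pp[D\notin\cA]+\sum_{\gamma\in\cA,\ \gamma\ne0}b^{|\gamma|}=o(1).
\]

\emph{Case 2: $\omega^\perp\le\omega_1$.} Apply Lemma~\ref{lem:count} to $G$, and let
\[
\varphi=\sum_{g\in\cA}\widehat{\sqrt f}(g)\,\chi_g .
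\]
Write $\E_u$ for the uniform average. Then $\E_u\varphi^2\le1$ and $\E_u[\sqrt f\,\varphi]=\Pp[G\in\cA]=1-o(1)$. The norm of a symmetric nonnegative matrix is at most its largest row sum, so~\eqref{eq:row} gives
\[
\E_u[f\varphi^2]=\sum_{g,g'\in\cA}\widehat{\sqrt f}(g)\,\widehat{\sqrt f}(g')\,\rho^{|g+g'|}\le2 .
\]
Split $\E_u[\sqrt f\,\varphi]$ according to whether $f\ge32$, and apply Cauchy--Schwarz to each part. We obtain
\begin{equation}\label{eq:gram}
1-o(1)\le\frac{\E_u[f|\varphi|]}{\sqrt{32}}+\sqrt{\Pp[f(Y)<32]}\le\frac14+\sqrt{\Pp[f(Y)<32]} .
\end{equation}
On the other hand, the transmitted codeword alone contributes enough to give
\[
\log f(Y)\ge(1-R)N+\log\big(p^{|Z|}(1-p)^{N-|Z|}\big).
\]
The right side has mean $N(h(p^*)-h(p))=\Omega(N^{1/2+\eta})$ and variance $O(N)$. Hence $\Pp[f(Y)<32]=o(1)$, which contradicts~\eqref{eq:gram}.

\emph{Case 3: $\omega>\omega_1$ and $\omega^\perp>\omega_1$.} Since $\psi(\mu)\le\mu^2/2$, we have $\E\mu_x^2\ge2\omega_1$. Averaging~\eqref{eq:bayes} over $Y_x$, and using $\omega_*=(1-\rho^2)/2$, gives
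\[
\omega=\omega_*\,\E\frac{1-\mu_x^2}{1-\rho^2\mu_x^2}\le\omega_*\big(1-2(1-\rho^2)\omega_1\big).
\]
So the set $B$ of Lemma~\ref{lem:localize} satisfies $N-\E|B|=\Omega(N)$ and $\E\rk(B)\le(1-R)\E|B|+o(N)$. In view of Lemma~\ref{lem:local}, this contradicts Lemma~\ref{lem:spread}.
\end{proof}

\subsection{RM Codes Have Scaling Exponent 2}\label{sec:finish}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:success} with $\eta/2$ in place of $\eta$, and call the resulting point $p_0$. Now let $p$ be the crossover probability of the BSC with capacity $C$. It need not be close to $p^*$. Concavity of $h$ gives $p^*-p\ge\Delta p^*/h(p^*)$. Since $p^*-p_0\le2N^{-1/2+\eta/2}$, we have $p_0-p\ge c\Delta$ for a constant $c>0$.

Define
\[
\Lambda(z)=\max\big\{|z|-|z+\gamma|:\ \gamma\in\cC,\ |\gamma|>L\big\}.
\]
Since $|z|-|z+\gamma|=2|\supp z\cap\supp\gamma|-|\gamma|$, the function $\Lambda$ is non-decreasing in $z$ and changes by at most $2$ when one bit flips. If $\Lambda(Z)\ge0$, the transmitted codeword has posterior probability at most $\frac12$. Therefore
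\[
\Pp_{p_0}[\Lambda\ge0]\le2\,\Pp_{p_0}[D\ne0]=o(1).
\]

Noise at level $p_0$ is obtained from noise $z$ at level $p$ by changing each zero to a one, independently, with probability at least $c\Delta$. If $\Lambda(z)<0$, then $z$ has at least $L/2$ zeros in the support of a maximizing $\gamma$. In that case $\Lambda$ increases by at least $c\Delta L/2$ with probability $1-o(1)$. It follows that $\Pp_p[\Lambda\ge-c\Delta L/2]=o(1)$.

We have $\Delta L\ge N^{1/2+\eta-o(1)}$, while the mean and median of $\Lambda$ differ by $O(\sqrt N)$. McDiarmid's inequality now gives
\[
\Pp_p[\Lambda\ge0]\le\exp\big(-\Omega(\Delta^2L^2/N)\big)=\exp\big(-\Delta^2N^{1-o(1)}\big).
\]
Codewords of weight at most $L$ are handled by the Bhattacharyya bound and Lemma~\ref{lem:light}. Thus the block-error probability $P$ on the BSC satisfies
\[
P\le\exp\big(-N^{-o(1)}\min\{N\Delta^2,\sqrt N\}\big).
\]

On any BMS channel of capacity $C$, the block-error probability of MAP decoding is at most $H(X|Y)$. By Lemma~\ref{lem:bsc} and Fano's inequality, this is at most $h(P)+NP\le(N+2)\sqrt P$. Since $\min\{N\Delta^2,\sqrt N\}\ge N^{2\eta}$, the stated bound follows for large $m$.
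\end{proof}

\section{Proofs}\label{sec:proofs}

\subsection{Reed--Muller Codes}

\begin{proof}[Proof of Lemma~\ref{lem:nik2}]
Let $n=\lfloor m/(J+1)\rfloor$, $n'=\lfloor(1-1/J)n\rfloor$, and $k=Jn'$. Then $k\ge(1-3/J)m$. Split the coordinates of $\F^m$ into $J+1$ segments of length $n$, ignoring leftovers. Split those of $\F^k$ into $J$ consecutive segments of length $n'$.

Choose a constant $\beta=\beta(J)>0$ so small that $(\frac12+\beta)n'\le(\frac12-\beta)n$, and so that there is a linear code with length $\lceil(\frac12-\beta)n\rceil$, dimension $\lfloor(\frac12+\beta)n'\rfloor$, and distance at least $2\beta n$. The Gilbert--Varshamov bound allows this, because the required rate stays below $1$ as $\beta\to0$.

Call a point of either space good if the fraction of ones in each of its segments is within $\beta$ of $\frac12$. Let $A$ consist of the points of $\F^m$ having a segment with at most $(\frac12-\beta)n$ ones. Hoeffding's inequality gives the claims about the sizes of these sets.

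Given good $y$ and $v$, define a linear map $\Phi\colon\F^k\to\F^m$ as follows. In segment $i$ of the input $e$, take the bits at positions where $v$ is one. Encode them with the code above, and write the result at positions of segment $i$ where $y$ is one. Copy the remaining bits of input segment $i$ to positions of segment $i+1$ where $y$ is zero. Set all other output bits to zero. The map $\Phi$ is injective, and $u\mapsto y+\Phi(u+v)$ sends $v$ to $y$.

Suppose that $u$ precedes $v$. Then the first nonzero coordinate of $e=u+v$ is at a position where $v$ is one, say in segment $i$. All earlier segments of $e$ vanish. Hence segment $i$ of $\Phi(e)$ is a nonzero codeword supported on the ones of $y$. Segment $i$ of $y+\Phi(e)$ therefore has at most $(\frac12+\beta)n-2\beta n$ ones, and so $y+\Phi(e)\in A$.
\end{proof}

\subsection{Background}

\begin{proof}[Proof of Lemma~\ref{lem:light}]
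Let $r'$ be the order of $\cD$, and let $\ell=\lfloor m^{0.6}/2\rfloor$. We describe a codeword $\gamma$ of weight $w\le L$ using $o(w)$ bits. Note that $w\ge2^{m-r'}=N^{1/2-o(1)}$.

For a random linear subspace of dimension $\ell$, each point of $\supp\gamma$ shares its block with another such point with probability at most $w2^\ell/N\le2^{-\ell}$. Choose a subspace for which at most $w2^{-\ell}$ points do so. Record the subspace and those points, using $m^2+(m+1)w2^{-\ell}$ bits.

In coordinates $(s,v)$ adapted to the blocks, consider the $\ell+1$ functions of $s$ given by $\sum_v\gamma(s,v)$ and $\sum_vv_i\gamma(s,v)$. They determine $\gamma$ on every block that contains at most one point of its support. Each has weight at most $w$ and belongs to $\RM(r'-\ell+1,m-\ell)$. By Hoeffding's inequality, this code has rate at most $\epsilon=\exp(-m^{0.2}/10)$. Some translate of a fixed information set thus contains at most $\epsilon w$ ones of the function. Recording the translate and those ones takes $m+(m+1)\epsilon w$ bits per function.

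The total length is $o(w)$, uniformly in $w$. So there are at most $b^{-w/2}$ codewords of weight $w$, and summing over $w$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:high}]
We use the following inequality of Samorodnitsky, in the form given in~\cite{HSS}. For any binary linear code and any $\epsilon\in[0,1]$, the quantity $\log\sum_\gamma(2^\epsilon-1)^{|\gamma|}$, summed over codewords, is at most the equivocation of a uniform codeword on the BEC with erasure probability $\epsilon$.

Let $\tau=\lfloor k^{0.4}\rfloor$, and define $\epsilon$ by $R(d,k-\tau)=1-2\epsilon$. For $1\le t(d)\le\ln m$, Stirling's formula gives $\epsilon\ge2\exp(-C_0t(d)^2)$ with an absolute constant $C_0$. Hence $2^\epsilon-1\ge\theta_d$.

We bound the equivocation by the argument of~\cite{Pf}. By the chain rule and transitivity, the other outputs of $\RM(d,k-\tau)$ fail to determine a given bit with probability at most $(1-2\epsilon)/(1-\epsilon)\le1-\epsilon$. If the other outputs of $\RM(d,k)$ fail to determine a bit, then so do those in every affine subspace of codimension $\tau$ through it. Each other point lies in at most a fraction $2^{-\tau}$ of these subspaces. Finner's inequality~\cite{Fin} therefore bounds the failure probability by $(1-\epsilon)^{2^\tau}$.

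The equivocation is thus at most $2^k\exp(-\epsilon2^\tau)\le N^{-2}$, which proves the first claim. The function $\gamma\mapsto\theta_d^{|\gamma|}$ has nonnegative Fourier coefficients. By Poisson summation, its sum over a coset is at most its sum over the code.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AS} E.~Abbe and C.~Sandon, ``A proof that Reed--Muller codes achieve Shannon capacity on symmetric channels,'' \emph{FOCS}, 2023; arXiv:2304.02509.
\bibitem{BEC} ``Optimal finite-length scaling for Reed--Muller codes on the BEC,'' arXiv:2612.22719, 2026.
\bibitem{Fin} H.~Finner, ``A generalization of H\"older's inequality and some probability inequalities,'' \emph{Ann. Probab.}, 1992.
\bibitem{HKOPU} H.~Hassani, S.~Kudekar, O.~Ordentlich, Y.~Polyanskiy, and R.~Urbanke, ``Almost optimal scaling of Reed--Muller codes on BEC and BSC channels,'' \emph{ISIT}, 2018; arXiv:1801.09481.
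\bibitem{HSS} J.~H\k{a}z\l{}a, A.~Samorodnitsky, and O.~Sberlo, ``On codes decoding a constant fraction of errors on the BSC,'' \emph{STOC}, 2021.
\bibitem{KLP} T.~Kaufman, S.~Lovett, and E.~Porat, ``Weight distribution and list-decoding size of Reed--Muller codes,'' \emph{IEEE Trans. Inf. Theory}, 2012.
\bibitem{Kn} F.~B.~Knight, ``A reduction of continuous square-integrable martingales to Brownian motion,'' \emph{Lecture Notes in Math.} 190, 1971.
\bibitem{KKM} S.~Kudekar, S.~Kumar, M.~Mondelli, H.~D.~Pfister, E.~\c{S}a\c{s}o\u{g}lu, and R.~Urbanke, ``Reed--Muller codes achieve capacity on erasure channels,'' \emph{IEEE Trans. Inf. Theory}, 2017.
\bibitem{MS} F.~J.~MacWilliams and N.~J.~A.~Sloane, \emph{The Theory of Error-Correcting Codes}, North-Holland, 1977.
\bibitem{Mar} K.~Marton, ``A simple proof of the blowing-up lemma,'' \emph{IEEE Trans. Inf. Theory}, 1986.
\bibitem{Mon} A.~Montanari, ``Estimating random variables from random sparse observations,'' \emph{Eur. Trans. Telecommun.}, 2008.
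\bibitem{Pf} H.~D.~Pfister, ``Yet another proof that Reed--Muller codes achieve capacity,'' arXiv:2612.50946, 2026.
\bibitem{PR} H.~D.~Pfister and G.~Reeves, ``From symmetry to capacity: Nested codes on binary memoryless symmetric channels,'' arXiv:2504.15394, 2025.
\bibitem{PPV} Y.~Polyanskiy, H.~V.~Poor, and S.~Verd\'u, ``Channel coding rate in the finite blocklength regime,'' \emph{IEEE Trans. Inf. Theory}, 2010.
\bibitem{RT} P.~Raghavendra and N.~Tan, ``Approximating CSPs with global cardinality constraints using SDP hierarchies,'' \emph{SODA}, 2012.
\bibitem{RP} G.~Reeves and H.~D.~Pfister, ``Reed--Muller codes on BMS channels achieve vanishing bit-error probability for all rates below capacity,'' \emph{IEEE Trans. Inf. Theory}, 2024; arXiv:2110.14631.
\bibitem{Ren} J.~M.~Renes, ``Duality of channels and codes,'' \emph{IEEE Trans. Inf. Theory}, 2018.
\bibitem{Sas} E.~\c{S}a\c{s}o\u{g}lu, \emph{Polar Coding Theorems for Discrete Systems}, Ph.D. thesis, EPFL, 2011.
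\bibitem{SS} O.~Sberlo and A.~Shpilka, ``On the performance of Reed--Muller codes with respect to random errors and erasures,'' \emph{SODA}, 2020.
\end{thebibliography}

\end{document}
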